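\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{microtype}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{enumitem}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\HF}{\mathbf{H}\mathfrak{F}}
\DeclareMathOperator{\F}{\mathcal{F}}
\DeclareMathOperator{\FP}{\mathcal{FP}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator*{\hocolim}{hocolim}

\numberwithin{equation}{section}

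\begin{document}

\title{Amenable groups of type $\F_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group is of type $\F_\infty$ if it has a classifying space with finitely many cells in each dimension. We prove that every finitely generated recursively presented amenable group embeds in an amenable group of type $\F_\infty$. We also construct a residually finite amenable group of type $\F_\infty$ that is not elementary amenable, which settles Day's problem for groups of type $\F_\infty$. The groups arise from infinite sequences of permutational wreath products. In the appendix, we construct the virtually abelian groups with vanishing low-dimensional homology on which these wreath products are built.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

Following Day \cite{day}, we call a group \emph{elementary amenable} if it can be obtained from finite and abelian groups by taking subgroups, quotients, extensions and directed unions. Day's problem asks whether all amenable groups arise in this way. Grigorchuk found a finitely generated counterexample \cite{grig84}, and later a finitely presented one \cite{grig98}. In this paper we settle the problem for groups that satisfy all the higher analogues of finite presentability.

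Recall that a group has \emph{type $\F_n$} if it is the fundamental group of an aspherical complex whose $n$-skeleton is finite. Thus $\F_1$ means finitely generated, and $\F_2$ means finitely presented. It has \emph{type $\F_\infty$} if this holds for every $n$. The homological version, type $\FP_\infty$, is weaker.

Our main result is an embedding theorem.

\begin{theorem}
\label{intro thm embedding}
Every finitely generated recursively presented amenable group embeds in an amenable group of type $\F_\infty$.
\end{theorem}

Conversely, a finitely generated subgroup of an amenable group of type $\F_\infty$ is amenable and recursively presented, so this determines all such subgroups. The construction is of interest even when its input is the trivial group.

\begin{theorem}
\label{intro thm day}
There exists a residually finite amenable group of type $\F_\infty$ that contains $\Z^m$ for every $m$. In particular, it is not elementary amenable.
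\end{theorem}

These results are in sharp contrast with the elementary amenable case. Kropholler \cite{kropholler} proved that a group of type $\FP_\infty$ in his class $\HF$, which contains all countable elementary amenable groups, has finite rational cohomological dimension. In fact, elementary amenable groups of type $\FP_\infty$ are constructible, and virtually have a finite classifying space \cite[Theorem 1.1]{KMN}. So not even $\Z\wr\Z$ embeds in such a group, and the group in Theorem~\ref{intro thm day} lies outside $\HF$.

\medskip

\textbf{Earlier work.} Besides Grigorchuk's example, finitely presented amenable groups that are not elementary amenable include an HNN extension of the Basilica group \cite{BV}, and the simple group recently constructed in \cite{oai:simple}. For type $\F_\infty$, the long-standing candidate was Thompson's group $F$ \cite{BG}, whose non-amenability was recently announced \cite{oai:F}. As far as we know, all amenable groups of type $\F_\infty$ in the literature are virtually soluble.

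Without amenability, Theorem~\ref{intro thm embedding} becomes the higher-dimensional version of Higman's embedding theorem \cite{higman}; see \cite[Question 1.3]{FFZ}. This was proved in \cite{oai:universal}, and homological versions are due to Bartholdi and Mikhailov \cite{BM}. The group in \cite{oai:universal} contains all finitely presented groups, so it is far from amenable. Our proof does not use these results.

\medskip

\textbf{Towers of wreath products.} We construct finite acyclic complexes $X_1,X_2,\ldots$ whose fundamental groups satisfy
\[
G_k\cong G_{k+1}\wr_{\Omega_k}A_k,
\]
where $A_k$ is virtually abelian and $\Omega_k$ is a finite set. The connectivity of the universal cover of $X_k$ tends to infinity with $k$, and this makes $G_1$ of type $\F_\infty$. There are two kinds of steps in the tower. The first (Section~\ref{sec:conf}) starts from any finite acyclic complex, and gives a large model for a wreath product in which any few cells carry an amenable subgroup. The second (Section~\ref{sec:small}) starts from a complex described by a circuit, and gives a model for a wreath product whose size is polynomial in that of the circuit. Applying the second step to the output of the first produces very good F{\o}lner sets. Since the second step also makes complexes smaller, Kleene's recursion theorem lets us continue the tower forever (Section~\ref{sec:tower}).

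This use of self-reference is modelled on the fixed-point tilings of Durand, Romashchenko and Shen \cite{DRS}, and resembles the compression argument in \cite{MIP}. That direct powers of superperfect groups have very few relations is due to Bridson \cite{bridson}, and Lemma~\ref{lem:cubes} is a higher-dimensional relative of this. On fundamental groups, Section~\ref{sec:conf} is close to the Coxeter covers of Rowen, Teicher and Vishne \cite{RTV}. Generating sets with small F{\o}lner constants were obtained from approximations to amenable groups by Osin \cite{osin}.

\section{Acyclic complexes}\label{sec:acyclic}

In this section we collect the homotopy theory that we need. A space is \emph{$n$-acyclic} if it is connected and its integral homology vanishes in degrees $1,\ldots,n$. A map is \emph{$n$-connected} if its homotopy fibres are $(n-1)$-connected. Homotopy colimits preserve $n$-connected maps, and a homotopy colimit of acyclic spaces over a poset with a least element is acyclic. For a group $A$ with a finite right $A$-set $\Omega$, we write
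\[
X\wr A=(X^\Omega\times EA)/A,\qquad\text{where }(gx)_\omega=x_{\omega g}.
\]
If $X$ is connected, then $\pi_1(X\wr A)=\pi_1(X)\wr_\Omega A$, and $\pi_i(X\wr A)=\pi_i(X)^\Omega$ for $i\geq2$.

A \emph{complex} is a simplicial set, and it is \emph{reduced} if it has one vertex. Maps between finite complexes are taken to be simplicial after finitely many barycentric subdivisions of the domain. If such a map is $n$-connected, then this has a finite witness, namely a homotopy compressing the $n$-skeleton of the mapping cylinder into the domain. So finite complexes and maps with prescribed connectivity can be found by exhaustive search, once they are known to exist. All our virtually abelian groups $A$ are finitely generated, and we use computable models of $EA$ with finitely many orbits of simplices in each dimension.

Acyclicity enters through the following case of the relative Hurewicz theorem \cite[Theorem 4.37]{hatcher}.

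\begin{lemma}\label{lem:hurewicz}
Let $X\to Z$ be $i$-connected, where $i\geq1$, $X$ is acyclic and $H_{i+1}(Z)=0$. Then $\pi_{i+1}(Z,X)$ is normally generated by the elements $(\gamma\cdot\alpha)\alpha^{-1}$ with $\gamma\in\pi_1(X)$ and $\alpha\in\pi_{i+1}(Z,X)$. In particular, it vanishes if $\pi_1(X)$ acts trivially on it. \qed
\end{lemma}

\subsection{Block complexes}

Fix $n\geq2$, finite reduced acyclic complexes $K$ and $B$, and a simplicial map $B\to K$ that is onto on $\pi_1$. A connected space $V$ is \emph{$B$-generated} if $\pi_1(V)$ is generated by the images of $\pi_1(B)$ under pointed maps $B\to V$. Note that a conjugate of such an image is again such an image.

\begin{definition}[Block complex]
A \emph{block complex} is obtained from $K$ by successively attaching finitely many \emph{blocks} $B\times\Delta^i$, with $i\leq n$, along simplicial maps defined on $B\times\partial\Delta^i\cup *\times\Delta^i$. The \emph{closure} of a set of blocks is the smallest subcomplex that contains them and is a union of $K$ and blocks. We require that the closure of each block has at most $2^{n+1}$ blocks.
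\end{definition}

A block is attached along an inclusion with acyclic quotient, which is $1$-connected if $i\geq1$. So block complexes are reduced, acyclic and $B$-generated.

\begin{lemma}\label{lem:blocks}
Let $(V_\lambda)$ be a diagram of spaces under $K$, indexed by a finite poset with a least element. Suppose that each $V_\lambda$ is $n$-acyclic, $B$-generated, and homotopy equivalent to a complex with finite skeleta. Then there is a block complex $X$ whose blocks are labelled by the poset, such that $K$ and the blocks with label at most $\lambda$ form a subcomplex $X_\lambda$, and there are compatible $n$-connected maps $X_\lambda\to V_\lambda$ under $K$. Moreover, $X\simeq\hocolim X_\lambda$.

If $(V_\lambda)$ is a diagram of finite complexes, then the blocks labelled $\lambda$ and their maps can be computed from the part of the diagram indexed by $\{\mu\leq\lambda\}$.
\end{lemma}

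\begin{proof}
We build $X^1\subseteq\cdots\subseteq X^n=X$ so that $X^i_\lambda\to V_\lambda$ is $i$-connected. For each $\lambda$ choose finitely many maps $B\to V_\lambda$ that generate $\pi_1(V_\lambda)$, and wedge their domains onto $K$, with label $\lambda$. This gives $X^1$.

Suppose that $X^i$ is built, with $i<n$. By \cite{wall}, the group $\pi_{i+1}(V_\lambda,X^i_\lambda)$ is generated by the $\pi_1$-orbits of finitely many elements $\alpha$. Represent each $\alpha$ by a pointed simplicial map $S\to X^i_\lambda$ from a triangulated $i$-sphere, together with an extension of $S\to V_\lambda$ over a disc $D$. Let $\beta\colon B\to X^1_\lambda$ range over the wedge summands added in the first step and the map $B\to K$. For each pair $(\alpha,\beta)$, attach $B\times S$ along $B\vee S$, and map it to $V_\lambda$ using a retraction $B\times D\to B\vee D$. This adds a block $B\times\tau$, labelled $\lambda$, for each simplex $\tau$ of $S$ other than the base point. Doing this for all $\lambda$ gives $X^{i+1}$.

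The pair $(X^{i+1}_\lambda,X^i_\lambda)$ is $i$-connected. So the maps $\beta$ generate $\pi_1(X^{i+1}_\lambda)$, and the orbits of the $\alpha$ generate $\pi_{i+1}(V_\lambda,X^{i+1}_\lambda)$. For a loop $\gamma$ in $B$, the map on $\gamma\times(D,S)$ shows that $\beta(\gamma)$ now fixes $\alpha$. Hence the action is trivial, and the relative group vanishes by Lemma~\ref{lem:hurewicz}.

This step increases the largest number of blocks in the closure of a block by at most $2^{i+1}$, which gives the required bound. The diagram $(X_\lambda)$ is obtained from the constant diagram $K$ by freely attaching cells, so its colimit is its homotopy colimit. For finite complexes, the choices for $\lambda$ can be made by exhaustive search, and they involve only indices $\mu\leq\lambda$.
\end{proof}

\subsection{Power cubes}

Let $\cC$ be a diagram indexed by the subsets of a finite set. Write $|\cC|$ for its last space, and $\partial\cC$ for the homotopy colimit over the proper subsets. We say that $\cC$ is \emph{$i$-cocartesian} if $\partial\cC\to|\cC|$ is $i$-connected. We use two standard facts. First, a cube is $i$-cocartesian if all its faces in some fixed set of directions are. Second, if the cube of subsets of $I$ is $i$-cocartesian whenever $|I|>c$, then $\hocolim_{|I|\leq c}\cC(I)$ maps by an $i$-connected map to the homotopy colimit over any larger downward closed family. The latter follows by adding the sets $I$ in order of size.

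A \emph{power cube} of dimension $m$ is a diagram of the form
\[
\cC(J)=\prod_{u}X_u^{S_u(J)},\qquad S_u(J)=\prod_{j\in J}S_{u,j},\qquad J\subseteq\{1,\ldots,m\}.
\]
Here $u$ ranges over a finite set, the $X_u$ are pointed acyclic spaces, the $S_{u,j}$ are finite sets (possibly empty), and the maps are induced by projections.

\begin{lemma}\label{lem:cubes}
Let $m_1=2$ and $m_{i+1}=2m_i+1$. Every power cube of dimension at least $m_i$ is $i$-cocartesian.
\end{lemma}

\begin{proof}
Faces and products of power cubes are power cubes, so it suffices to treat dimension exactly $m_i$. If $P$ is a perfect group, then $P^{S_1\times S_2}$ is generated by $P^{S_1}$ and $P^{S_2}$, as one sees from commutators of elements supported on a row and on a column. This gives the case $i=1$.

Assume the statement for $i$. For a power cube $\cC$ of dimension at least $m_i$, put $\pi(\cC)=\pi_{i+1}(|\cC|,\partial\cC)$ and $L\cC=\hocolim_{|J|<m_i}\cC(J)$. The map $L\cC\to\partial\cC$ is $i$-connected, so $\pi_{i+1}(|\cC|,L\cC)$ maps onto $\pi(\cC)$. If $\cC'$ and $\cC''$ have dimension $2m_i$, then taking unions of index sets gives a factorisation
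\[
L(\cC'\times\cC'')\to L\cC'\times L\cC''\to\partial(\cC'\times\cC'').
\]
Hence $\pi(\cC'\times\cC'')$ is generated by commuting images of $\pi(\cC')$ and $\pi(\cC'')$. The projections show that it is their direct product.

Now let $\cD$ have dimension $2m_i+1$. View it as a diagonal map of power cubes of dimension $2m_i$,
\[
\cC_0=\prod_u\cC^u\longrightarrow\cC_1=\prod_u(\cC^u)^{S_u}.
\]
Then $\partial\cD$ is the homotopy pushout of $|\cC_0|\leftarrow\partial\cC_0\to\partial\cC_1$. So $\partial\cC_1\to\partial\cD$ is $i$-connected, and $\pi(\cC_1)=\prod_u\pi(\cC^u)^{S_u}$ maps onto $\pi(\cD)$. The kernel is invariant under $\pi_1(\partial\cC_1)$, and contains the diagonal image of each $\alpha\in\pi(\cC^u)$. Acting in just one factor, we see that it contains $(\gamma\cdot\alpha)\alpha^{-1}$ in that factor, for all $\gamma\in\pi_1(\partial\cC^u)$. By Lemma~\ref{lem:hurewicz} it contains the whole factor. Thus $\pi(\cD)$ is trivial.
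\end{proof}

\subsection{Preparing the input}

\begin{lemma}\label{lem:input}
Let $H$ be a finitely generated recursively presented amenable group. Then there is a computable sequence $K_2\subseteq K_3\subseteq\cdots$ of finite reduced acyclic complexes whose union is a classifying space for an amenable group $\widehat H\geq H$.
\end{lemma}

\begin{proof}
Let $H^+\leq H^{\Z}\rtimes\Z$ be generated by the shift and the functions $\phi(h)$ that equal $h$ on the positive integers and $1$ elsewhere. Finitely generated subgroups of $H^+\cap H^\Z$ embed in finite powers of $H$, so $H^+$ is amenable. It is also finitely generated and recursively presented. The copy of $H$ at position $0$ lies in $H^+$, and satisfies $h=[u,\phi(h)]$, where $u$ is a shift.

Let $H'\leq H^{++}\wr\Alt(5)$ be generated by $\Alt(5)$ and its conjugates by $(x,1,1,1,1)$, where $x$ runs through a finite generating set of $H^{++}$. This group is finitely generated, recursively presented, perfect and amenable. It contains elements of the form $(g,*,1,1,1)$ and $(g,1,*,1,1)$ for each $g\in H^{++}$. Hence its first coordinate contains $[H^{++},H^{++}]\geq H^+$. Let $\widehat H$ be the union of $H\leq H'\leq H''\leq\cdots$. The identities $h=[u,\phi(h)]$ say that $\widehat H$ is binate, so it is acyclic \cite{berrick}.

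We build the $K_n$, with maps to $B\widehat H$, by alternating two operations. The first takes the next group among $H',H'',\ldots$, finds relations $x_j=w_j$ expressing its generators as products of commutators, and wedges on a reduced model of the acyclic presentation complex of $\langle x_j\mid x_j=w_j\rangle$. The second takes a pointed simplicial sphere $S\to K_n$ that is null-homotopic in $B\widehat H$, and attaches $K_n\times S$ along $K_n\vee S$. Such spheres can be enumerated, and we arrange that each is treated infinitely often.

Both operations preserve acyclicity. The union $K_\infty$ maps to $B\widehat H$ by a $1$-connected map. As in Lemma~\ref{lem:blocks}, its fundamental group acts trivially on all the relative homotopy groups. So the map is an equivalence, by Lemma~\ref{lem:hurewicz} and induction.
\end{proof}

For the next two sections, we fix $n\geq2$ and a finite reduced acyclic complex $K$. Put $t=n+5$, and let $\Lambda\leq\Z^t$ be the lattice of vectors with sum zero. The group $\Lambda\rtimes\Alt(t)$ is perfect. Its homology is finite in degrees $1,\ldots,n+1$, since in these degrees the exterior powers of $\Lambda\otimes\mathbb{Q}$ have no $\Alt(t)$-invariants. By Theorem~\ref{thm:covers} in the appendix, it is a quotient of an \emph{$n$-acyclic virtually abelian} group $\Gamma$. This group is infinite, and acts transitively on $t$ points.

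Apply Lemma~\ref{lem:blocks} to the single space $B\Gamma$, with a point in place of $K$ and an acyclic presentation complex as above in place of $B$. We obtain a finite reduced acyclic complex $B_\Gamma$ with an $n$-connected map to $B\Gamma$. From now on, block complexes are formed using $K$ and $B=B_\Gamma\vee K$.

\section{Configuration spaces}\label{sec:conf}

In this section we build a model for a wreath product in which small subcomplexes see almost nothing of the base.

\begin{proposition}\label{prop:local}
Let $K\subseteq K'\subseteq X$ be finite acyclic complexes, and let $L\geq1$. Then there exist a homotopy equivalence of finite pairs $(Y,Y')\to(X,K')$, a virtually abelian group $A$ with a finite $A$-set $\Omega$, a block complex $X^*$, and an $n$-connected map $X^*\to Y\wr A$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The subcomplex $K$ maps into a fibre $Y^\Omega$. Each coordinate is either constant or a map $K\to Y'$ representing $K\subseteq K'$, and the second case occurs.
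\item The closure of any $L$ blocks maps into $N\wr A$, for some subcomplex $N\subseteq Y$ that deformation retracts onto the union of $Y'$ and finitely many points.
\end{enumerate}
\end{proposition}

Replace $(X,K')$ by a homotopy equivalent pair of simplicial complexes, with $D$ vertices. For a large integer $M$, let $Y\subseteq[0,M]^D$ consist of the points that have some coordinate equal to $M$ and whose support spans a simplex of $X$. Define $Y'$ from $K'$ in the same way. These are unions of faces of the cube, and radial projection identifies $(Y,Y')$ with $(X,K')$. We subdivide $Y$ into unit cubes.

A \emph{brick} is a non-empty intersection of $Y$ with an integral box in $[0,M]^D$ whose sides are shorter than $M$. In each coordinate such a box contains at most one of the values $0$ and $M$, so a brick is star-shaped about a corner of its box. For the same reason, its intersection with $Y'$ is empty or contractible.

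A \emph{proper region} is the union of $Y'$ and a family of disjoint bricks that covers all the vertices. It deformation retracts as in (b). Its \emph{size} is the least possible number of vertices in those bricks that are not points. A \emph{region} is a proper region or $Y$ itself. Components of regions are acyclic. Regions are closed under intersection, and intersecting does not increase size. Finally, regions of total size $k<M$ lie in a common proper region of size at most $(2k)^D$: repeatedly replace two bricks that meet by the brick given by their bounding box.

Let $w$ assign a positive integer to each vertex of $Y$, and let $\Omega_w$ be a set with $w(v)$ points over each vertex $v$. For a region $N$, let $\Conf(N,w)$ be the component of $N\wr\Sym(\Omega_w)$ containing the configuration in which each point sits at its vertex. It is a product of factors $N_c\wr\Sym(\Omega_c)$, one for each component $N_c$ of $N$.

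We use Dror's acyclisation functor $\cA$ \cite{dror,HH}. The space $\cA V$ is acyclic, and is the homotopy fibre of the plus construction $V\to V^+$ on the maximal perfect subgroup of $\pi_1(V)$. Its fundamental group is a central extension of that subgroup, and $\cA$ preserves finite products up to natural equivalence. Put
\[
Z(N,w)=\cA\Conf(N,w),\qquad \Phi_R(N,w)=\hocolim_{N'\subseteq N,\ \mathrm{size}(N')\leq R}Z(N',w).
\]
Both spaces are acyclic.

\begin{lemma}\label{lem:regions}
For $1\leq i\leq n$ there are integers $R_i$ and $w_i$, depending only on $D$ and $n$, such that for all large $M$, all $w\geq w_i$ and all regions $N$, the map $\Phi_{R_i}(N,w)\to Z(N,w)$ is $i$-connected.
\end{lemma}

\begin{proof}
By homological stability for alternating groups \cite{hausmann,palmer}, we can choose $w_1\geq5$ so that $\Alt(m)\to\Alt(m+1)$ is an isomorphism on homology in degrees up to $n+2$, for all $m\geq w_1$.

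\emph{Generators.} Five points lying over a vertex or an edge of $N$ determine a map $\cA B\Alt(5)\to Z(N,w)$. We claim that these maps generate $\pi_1Z(N,w)$. This group is a perfect central extension of $\prod_c\pi_1(N_c)\wr\Alt(\Omega_c)$, so it is enough to generate each of these factors. Our copies of $\Alt(5)$ generate a subgroup that maps onto $\Alt(\Omega_c)$. Using $3$-cycles, we can carry a point $x$ around any loop $\gamma$ without moving two given points $x',x''$ over the same vertex. Conjugating $(x\,x'\,x'')$ by the result shows that the subgroup contains $(\gamma,\gamma^{-1},1)$ and $(\gamma,1,\gamma^{-1})$ in these three coordinates. Since $\pi_1(N_c)$ is perfect, taking commutators proves the claim. So we may take $R_1=2$.

Now assume the lemma for some $i<n$. We first record a consequence. Let $\mathcal U$ be a family of regions in $N$ that is closed under intersection, such that every region in $N$ of size at most $R_i$ lies in a member. Each of the latter regions then lies in a least member, so $\Phi_{R_i}(N,w)\simeq\hocolim_{\mathcal U}\Phi_{R_i}(-,w)$. Hence, for $w\geq w_i$,
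\begin{equation}\label{eq:cover}
\Phi_{R_i}(N,w)\to\hocolim_{\mathcal U}Z(-,w)\quad\text{is $i$-connected.}
\end{equation}
Choose $R=R_{i+1}$ so that a region of size at most $R_i$ and a unit cube always lie in a common region of size at most $R$. Fix $N$, and put
\[
\pi'(w)=\pi_{i+1}\bigl(Z(N,w),\Phi_{R_i}(N,w)\bigr),\qquad\pi(w)=\pi_{i+1}\bigl(Z(N,w),\Phi_R(N,w)\bigr).
\]
By \eqref{eq:cover}, both pairs are $i$-connected and $\pi'(w)\to\pi(w)$ is onto.

\emph{Removing a point.} Let $w\geq w_i+1$, let $y$ be a vertex, and let $w-y$ be the result of lowering $w(y)$ by one. We claim that adding a point at $y$ gives a surjection $\pi'(w-y)\to\pi(w)$.

Let $N_c$ be the component containing $y$. For $N'\subseteq N$, let $\widehat Z(N')$ be the covering space of $Z(N',w)$ in which one point lying in $N_c$ is marked. Let $\widehat\Phi$ be the corresponding cover of $\Phi_R(N,w)$, so that $\pi(w)=\pi_{i+1}(\widehat Z(N),\widehat\Phi)$. The position of the marked point gives a map $\widehat Z(N')\to N'\cap N_c$, which we functorially replace by a fibration. Its fibre over a vertex $v$ is the homotopy fibre of $\Conf(N',w-v)\to\Conf(N',w)^+$. The components of $N'$ are acyclic, so these plus constructions are those of products of symmetric groups. By the choice of $w_1$, the natural map from $Z(N',w-v)$ to the fibre over $v$ is $n$-connected.

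For a cube $\sigma$ of $N_c$, let $\Phi^\sigma\subseteq\widehat\Phi$ be the preimage of its open star. This is equivalent to the homotopy colimit of the fibres over any vertex $v$ of $\sigma$, taken over the regions $N'$ of size at most $R$ with $\sigma\subseteq N'\subseteq N$. By \eqref{eq:cover}, the map $\Phi_{R_i}(N,w-v)\to\Phi^\sigma$ is $i$-connected. It follows that $\Phi^\tau\to\Phi^\sigma$ is $i$-connected whenever $\sigma\subseteq\tau$.

Since $\widehat\Phi\simeq\hocolim_\sigma\Phi^\sigma$, the map from $\Phi^y$ to the homotopy fibre of $\widehat\Phi\to N_c$ is $i$-connected. This is Quillen's Theorem B in a range. (To see it, pull back to the path space of $N_c$ and take fibres over the $(i-1)$-st Postnikov sections, between which all maps are equivalences. We are left with $(i-1)$-connected spaces over a contractible base, with maps that are onto on $\pi_i$. Each of them then maps onto $\pi_i$ of the homotopy colimit.) Comparing the homotopy fibres of $\widehat\Phi$ and $\widehat Z(N)$ over $y$ proves the claim.

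\emph{Triviality of the action.} Let $w\geq w_{i+1}:=w_i+5$. Choose five points over a vertex or an edge of $N$, and let $w'$ be the result of removing them. By the claim, $\pi'(w')\to\pi(w)$ is onto. Taking unions of configurations gives compatible maps
\[
\Phi_{R_i}(N,w')\times\cA B\Alt(5)\to\Phi_R(N,w),\qquad Z(N,w')\times\cA B\Alt(5)\to Z(N,w).
\]
So the loops coming from $\cA B\Alt(5)$ act trivially on $\pi(w)$. The group $\pi_1\Phi_R(N,w)$ is generated by the groups $\pi_1Z(N',w)$, and hence by such loops. Thus $\pi(w)$ is trivial by Lemma~\ref{lem:hurewicz}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $w$ be constant, equal to $w_n$. Choose $R$ so that any $t$ regions of size at most $R_n$ lie in a region of size at most $R$. Then choose $M$ so large that Lemma~\ref{lem:regions} holds and any $L$ regions of size at most $R$ lie in a proper region.

Apply Theorem~\ref{thm:covers} to $\Alt(\Omega_w)$, obtaining a finite group $A_1$ and maps $BA_1\to P\to B\Alt(\Omega_w)$. Let $V_N$ be the homotopy pullback of
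\[
Z(N,w)\to\cA B\Alt(\Omega_w)\to P\leftarrow BA_1.
\]
It maps naturally to $N\wr A_1$. It is $n$-acyclic, because the fibre of $BA_1\to P$ is. It has finite skeleta up to homotopy, because its homotopy fibre over $\Conf(N,w)$ has finite homotopy groups. Since $Y$ is acyclic, $Z(Y,w)$ is the pullback of $\Conf(Y,w)$ to $\cA B\Alt(\Omega_w)$, so $V_Y\to Y\wr A_1$ is $n$-connected.

Homotopy colimits commute with these pullbacks, so Lemma~\ref{lem:regions} holds with $V_N$ in place of $Z(N,w)$. Hence $V_N^t$ receives an $n$-connected map from the homotopy colimit of the products $V_{N_1}\times\cdots\times V_{N_t}$, over regions $N_j\subseteq N$ of size at most $R_n$. The argument for \eqref{eq:cover} now shows that $\hocolim V_N^t\to V_Y^t$ is $n$-connected, where $N$ has size at most $R$. Letting $\Gamma$ permute the $t$ factors, we obtain an $n$-connected map
\[
\hocolim_{\mathrm{size}(N)\leq R}V_N\wr\Gamma\longrightarrow Y\wr A,\qquad A=A_1\wr\Gamma,\quad\Omega=\Omega_w\times\{1,\ldots,t\}.
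\]
Each $V_N\wr\Gamma$ is $n$-acyclic and has finite skeleta. Its fundamental group is normally generated by $\Gamma$, since $\pi_1(V_N)$ is perfect, so it is $B$-generated.

Let $N_0$ be the least region. Moving one point along a map $K\to Y'$ that represents the inclusion gives a map $K\to\Conf(N_0,w)$. As $K$ is acyclic, this lifts to $V_{N_0}$, with null-homotopic image in $BA_1$. Composing with the diagonal makes $(V_N\wr\Gamma)$ a diagram under $K$.

Lemma~\ref{lem:blocks} now gives $X^*$ and an $n$-connected map $X^*\to Y\wr A$ that takes each $X^*_N$ into $N\wr A$. Property (b) follows from the choice of $M$. Property (a) holds after a homotopy in $N_0\wr A$, extended block by block.
\end{proof}

\section{Small models for wreath products}\label{sec:small}

In this section we construct the second kind of step. Put $r=2n$ and $\Delta=\Gamma^r$. Let $E$ be the product of $r$ copies of the universal cover of $B_\Gamma$, with the product cell structure. Its vertex set is $\Delta$. We give $\Gamma$ the word metric defined by the edges of $B_\Gamma$, and $\Delta$ the maximum metric.

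Fix a normal subgroup $\Z^d$ of finite index in $\Gamma$. For $\ell\geq1$, put
\[
\Theta=\Gamma/4^\ell\Z^d,\qquad\Omega=\Theta^r,
\]
with $\Delta$ acting by right multiplication. The \emph{address} of an integer $0\leq j<2^\ell$ is the image of $(2^\ell j,0,\ldots,0)$ in $\Theta$. We can compute a constant $C\geq1$, independent of $\ell$, such that:
\begin{enumerate}[label=(C\arabic*)]
\item distinct addresses are at distance at least $2^\ell/C$ in $\Theta$;
\item for each $m\geq1$, the ball of radius $Cm$ in $\Delta$ contains a non-empty set $F_\Delta$ with $|F_\Delta g\setminus F_\Delta|\leq|g||F_\Delta|/m$ for all $g\in\Delta$.
\end{enumerate}
For (C2), take the product of a box in $\Z^{dr}$ with a transversal.

Let $X$ be a block complex whose blocks are numbered by distinct integers less than $2^\ell$. For $\theta\in\Theta$, let $D(\theta)$ be the closure of the block with address $\theta$, or $K$ if there is no such block. For $\omega\in\Omega$ and a cell $e=e_1\times\cdots\times e_r$ of $E$, put
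\[
D(\omega,e)=K\cup\bigcup_{j\,:\,e_j\text{ is a vertex}}D(\omega_je_j).
\]
This increases on passing to faces of $e$, and $D(\omega,ge)=D(\omega g,e)$. So the union
\[
\widetilde W=\bigcup_e\Bigl(\prod_{\omega}D(\omega,e)\Bigr)\times e
\]
is a $\Delta$-invariant subcomplex of $X^\Omega\times E$. Let $W=\widetilde W/\Delta$. By (C1), we have:
\begin{equation}\label{eq:window}
\parbox{0.84\textwidth}{If $U\subseteq\Delta$ is non-empty and has diameter less than $2^\ell/C$, then for each $\omega$ the union $\bigcup_{g\in U}D(\omega,g)$ is the closure of at most $r$ blocks.}
\end{equation}

\begin{lemma}\label{lem:W}
The map $W\to X\wr\Delta$ is $n$-connected.
\end{lemma}

\begin{proof}
We show that $\widetilde W\to X^\Omega$ is $n$-connected. It suffices to show that the fibre over each product cell $\prod\sigma_\omega$ of dimension at most $n$ is $(n-1)$-connected. Since $X$ is reduced, at most $n$ of the cells $\sigma_\omega$ lie outside $K$. Each of these imposes a condition on a point $p\in E$, of the form ``$p_j\in S_j$ for some $j$'', where the $S_j$ are non-empty sets of vertices. The fibre is the set of points that satisfy all these conditions. We may assume that the factors of $E$ are contractible, since this can be arranged by attaching cells of dimension greater than $n$.

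We claim that $k\leq q$ conditions of this form in a product of $q$ factors define an $(q-k-1)$-connected space $U$. This is clear if $k=0$. If $k=q$, then $U$ is non-empty, as required. Otherwise, let $U'$ be the space defined by the same conditions using only the first $q-1$ factors. For each vertex $v$ of the last factor that satisfies some of the conditions, let $U_v\supseteq U'$ be defined by the remaining ones. Then $U$ is homotopy equivalent to the union of the spaces $U_v$, glued along $U'$. By induction $U'$ is $(q-k-2)$-connected and each $U_v$ is $(q-k-1)$-connected, which proves the claim. Now take $q=2n$.
\end{proof}

Next we replace $W$ by a complex that can be much smaller than $X$. A \emph{type} is an isomorphism class of block complexes with linearly ordered blocks, equipped with a covering by $r$ subcomplexes, each of which is $K$ or the closure of a block. There are finitely many types, and isomorphisms between representatives are unique. The \emph{type of $\omega\in\Omega$} is that of $D(\omega,1)$, with the subcomplexes $D(\omega_j)$.

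A \emph{circuit} is a finite ordered set of \emph{wires}, taking values in finite alphabets that do not depend on $\ell$. The input wires encode an element $\omega\in\Omega$, each coordinate being given by an element of $\Gamma/\Z^d$ and $2\ell d$ bits. Every other wire is a prescribed function of at most three earlier wires. Some disjoint lists of non-input wires are designated as outputs: one list for each edge of $E$ from $1$ to a vertex $\delta$, and one further list. The circuit \emph{describes $X$} if, for all $\omega$, these lists encode the elements $\omega\delta$ and the type of $\omega$, respectively.

\begin{proposition}\label{prop:small}
To every circuit one can associate a block complex $\widehat X$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The blocks of $\widehat X$ are indexed by certain pairs $(I,j)$, where $I$ is a set of at most $c$ wires and $j\leq c$. Whether $(I,j)$ is a block, and if so its closure with all attaching maps, can be read from a finite table, given the restriction of the circuit to $I$.
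\item If the circuit describes $X$, then there is an $n$-connected map $\widehat X\to W$ that is simplicial after $c$ subdivisions, and restricts to the diagonal map $K\to X^\Omega\times\{1\}$.
\end{enumerate}
The constant $c$ and the table can be computed from $n$, $K$, $\Gamma$ and $B_\Gamma$. They do not depend on $\ell$ or on the circuit.
\end{proposition}

\begin{proof}
Place a copy of the circuit, and a variable whose value is a type, at every vertex of $E$. Consider the following equations:
\begin{itemize}
\item the equations defining the wires in each copy;
\item for each edge from $g$ to $g\delta$, each output wire for that edge at $g$ equals the corresponding input wire at $g\delta$;
\item each output wire for the type at $g$ equals the corresponding symbol of the type placed at $g$.
\end{itemize}
By the \emph{restriction of the circuit to $I$} we mean the ordered set $I$, with the alphabets of its wires and those equations that involve no wires outside $I$.

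For each cell $e$, choose a finite connected subcomplex $\cN(e)\subseteq E$ containing it, such that $\cN(ge)=g\cN(e)$, and $\cN(e)\subseteq\cN(e')$ when $e'$ is a face of $e$. This is possible by descending induction on dimension.

For a set $I$ of wires, let $S_I(e)$ be the set of assignments, at each vertex of $\cN(e)$, of a type and of values for the wires in $I$, subject to two requirements. First, all equations at vertices and edges of $\cN(e)$ that involve no wires outside $I$ must hold. Second, for each cell $f$ of $\cN(e)$, the types at the vertices of $f$ must agree when restricted to the indices $j$ for which $f_j$ is a vertex. For $u\in S_I(e)$, let $D_u(e)$ be the block complex underlying this common restriction for $f=e$. Put
\[
P_I(e)=\prod_{u\in S_I(e)}D_u(e).
\]
Restricting assignments gives $\Delta$-equivariant, functorial maps $P_I(e)\to P_{I'}(e')$, for $I\subseteq I'$ and $e'$ a face of $e$.

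Let $\widetilde V_I$ be the union of the spaces $(\hocolim_{f\geq e}P_I(f))\times e$. Its fibre over a point in the interior of $e$ is equivalent to $P_I(e)$. The quotient $V_I=\widetilde V_I/\Delta$ is a finite complex, and it maps to $B_\Gamma^r$ with acyclic $B$-generated fibres and with a section up to homotopy. So $V_I$ is acyclic and $B$-generated. The diagonal $K\to P_I(1)$ makes $(V_I)$ a diagram under $K$.

Let $c_0=15m_n$, with $m_n$ as in Lemma~\ref{lem:cubes}. Define $\widehat X$ by applying Lemma~\ref{lem:blocks} to $(V_I)_{|I|\leq c_0}$. The part of the diagram below $I$ depends only on the restriction of the circuit to $I$, for which there are finitely many possibilities. Making the choices in Lemma~\ref{lem:blocks} once for each possibility gives the table and the constant $c$. This proves (a).

Suppose that the circuit describes $X$. Each $\omega\in\Omega$ gives an element of $S_I(e)$, by running the circuit at $g$ on the input $\omega g$. Evaluating at these elements gives compatible maps $P_I(e)\to\prod_\omega D(\omega,e)$, and hence simplicial maps $V_I\to W$. If $I$ is the set of all wires, then $\Omega\to S_I(e)$ is a bijection, since $\cN(e)$ is connected. In this case $P_I(e)=\prod_\omega D(\omega,e)$.

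Now fix $e$ and a set $I$ with $|I|>c_0$. Join two wires of $I$ if they occur in a common equation that involves no wires outside $I$. Each non-input wire accounts for at most seven edges, so this graph has average degree at most $14$. It therefore has an independent set $I_0$ of size $m_n$. For each $I_1\subseteq I\setminus I_0$ and each $u\in S_{I_1}(e)$, the extensions of $u$ to different wires of $I_0$ can be chosen independently. So $J\mapsto P_{I_1\cup J}(e)$, for $J\subseteq I_0$, is a power cube. By Lemma~\ref{lem:cubes}, the cube of subsets of $I$ is $n$-cocartesian.

It follows that $\hocolim_{|I|\leq c_0}P_I(e)\to\prod_\omega D(\omega,e)$ is $n$-connected for every $e$. Hence $\hocolim_{|I|\leq c_0}V_I\to W$ is $n$-connected, and so is $\widehat X\to W$. This proves (b).
\end{proof}

\section{Towers of wreath products}\label{sec:tower}

In this section we prove Theorems~\ref{intro thm embedding} and~\ref{intro thm day}. Fix a computable sequence $K_2\subseteq K_3\subseteq\cdots$ of finite reduced acyclic complexes, whose union is a classifying space for an amenable group $\widehat H$. For each $n$, we use the constructions above with $K=K_n$, and we write $C_n$ for the constant $C$.

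\subsection{The construction}

We will build finite reduced acyclic complexes $X_1,X_2,\ldots$, with maps
\begin{equation}\label{eq:tower}
X_k\to X_{k+1}\wr A_k,
\end{equation}
where $A_k$ is virtually abelian and acts on a finite set $\Omega_k$. The sequence is divided into finite consecutive \emph{phases}, numbered $n_0,n_0+1,\ldots$. In phase $n$, the $X_k$ are block complexes containing $K_n$, and the maps \eqref{eq:tower} are $n$-connected.

For $k$ in phase $n$, let $b_k\geq1$ be a number such that the subdivision needed to make \eqref{eq:tower} simplicial multiplies the number of simplices in a complex of dimension at most $n$, and the length of an edge path, by at most $b_k$. Put
\[
M_k=b_1\cdots b_k\,|\Omega_1|\cdots|\Omega_{k-1}|.
\]

\begin{proposition}\label{prop:tower}
There is such a sequence in which, for each $n\geq n_0$:
\begin{itemize}
\item the last map of phase $n$ comes from Proposition~\ref{prop:local}, with $K'=K_{n+1}$ and $L=2n$;
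\item the other maps of phase $n$, of which there is at least one, are composites $\widehat X\to W\to X\wr\Delta$ as in Section~\ref{sec:small};
\item the last of these other maps has an index $k$ and a parameter $\ell$ with
\begin{equation}\label{eq:gap}
2^\ell>8C_n^2n^2M_k.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Choose a computable function $\kappa_n\geq n$ that bounds the time needed to write down $K_n$, $\Gamma$, $B_\Gamma$, the list of types, and the table of Proposition~\ref{prop:small}. We also ask that it bounds $c$ and the resulting factor $b_k$, and that $|\Omega|\leq2^{\kappa_n\ell}$ for all $\ell$. For $s\geq\kappa_n$, put $\ell_s=2^{s^2}$.

Fix a universal one-tape Turing machine with polynomial overhead. Given a program $\mathsf P$ and $n\geq n_0$, consider the circuit, with parameter $\ell_s$, whose non-input wires record the first $2^{s^3}$ steps of the run of $\mathsf P$ on the input $(n_0,n,s,\omega)$. The outputs are read from the last row. Each entry of such a computation table is a function of three entries in the row before. So the wires can be numbered using $O(s^3)$ bits, and the restriction to a set of at most $c$ wires can be written down in time polynomial in $s$, \emph{without running $\mathsf P$}.

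Let $X(n,s)$ be the block complex associated to this circuit. It is defined whatever $\mathsf P$ does. Its blocks can be numbered using $O(\kappa_ns^3)$ bits, and the closure of a block can be computed from its number in time polynomial in $s$.

By the recursion theorem, we may define $\mathsf P$ with access to its own text. It uses the following subroutine $\Sigma(n)$, whose running time we call $h_n$. Phase $n$ will be
\[
X(n,\kappa_n),\ X(n,\kappa_n+1),\ \ldots,\ X(n,h_n),\ X_n^*,
\]
where $X_n^*$ is the output of $\Sigma(n)$.
\begin{enumerate}
\item Run $\Sigma(n_0),\ldots,\Sigma(n-1)$, and compute the product $\tau$ of the numbers $b_k|\Omega_k|$ over all earlier phases.
\item Compute $s^*\geq\kappa_n$ such that
\[
2^{\ell_s}>8C_n^2n^2\,\tau\,\kappa_n^{s}\,2^{2\kappa_n\ell_{s-1}}\quad\text{for all }s\geq s^*,
\]
and wait for $s^*$ steps. This is possible because $\ell_s=2^{2s-1}\ell_{s-1}$.
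\item Write down $X=X(n+1,\kappa_{n+1})$. Search for data as in Proposition~\ref{prop:local}, for $K_n\subseteq K_{n+1}\subseteq X$ and $L=2n$. Output these data, calling the block complex $X_n^*$.
\end{enumerate}
The conditions in (3) have finite witnesses, and $X$ is acyclic regardless of the behaviour of $\mathsf P$. So $\Sigma(n)$ halts, by induction on $n$.

On the input $(n_0,n,s,\omega)$, the program $\mathsf P$ runs $\Sigma(n)$ for $s$ steps. It then outputs the elements $\omega\delta$ and the type of $\omega$. The type is taken with respect to $X_n^*$ if $\Sigma(n)$ has halted, and with respect to $X(n,s+1)$ otherwise. This requires the closures of at most $2n$ blocks. So the running time is bounded by a polynomial in $\ell_s$ that does not depend on $n_0$, $n$ or $s$.

Choose $n_0$ so large that, for all $n\geq n_0$ and $s\geq\kappa_n$, this time is less than $2^{s^3}$, and the numbers of the blocks concerned have fewer than $\ell_s$ bits. Then the circuit defining $X(n,s)$ describes $X(n,s+1)$ for $s<h_n$, and describes $X_n^*$ for $s=h_n$. Proposition~\ref{prop:small} and Lemma~\ref{lem:W} give the maps out of the complexes $X(n,s)$, and step (3) gives the map out of $X_n^*$. Finally $h_n\geq s^*$, which implies \eqref{eq:gap}.
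\end{proof}

Put $G_k=\pi_1(X_k)$ and $G=G_1$. Since the maps \eqref{eq:tower} are $2$-connected, we have $G_k\cong G_{k+1}\wr_{\Omega_k}A_k$. Iterating gives
\begin{equation}\label{eq:split}
G\cong G_k\wr_{\Omega_1\times\cdots\times\Omega_{k-1}}Q_k,
\end{equation}
where $Q_k$ is the iterated wreath product of $A_1,\ldots,A_{k-1}$. The sets $\Omega_j$ are finite, so $Q_k$ is finitely generated and virtually abelian.

\subsection{Finiteness properties}

Let $X_k$ be in phase $n$, and let $f\colon S\to X_k$ be a simplicial map from a triangulated sphere or disc of dimension at most $n$. If its composite with \eqref{eq:tower} lifts to $X_{k+1}^{\Omega_k}\times EA_k$, then we call the coordinates $S\to X_{k+1}$ of a lift the \emph{children} of $f$. Repeating this defines the \emph{descendants} of $f$. They always exist if $S$ is simply connected.

By construction, the descendants of a map into $K_n$ are constant, or else homotopic, within some $K_m$, to the original map. We also have the following.

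\begin{lemma}\label{lem:descend}
Suppose that all descendants of $f$ exist. Then for all large $m$, each descendant of $f$ in $X_m^*$ lies in the closure of at most $2m$ blocks.
\end{lemma}

\begin{proof}
Let $m>n$ be at least the number of simplices of $S$. Let $X_j$ be the complex just before $X_m^*$. A descendant in $X_j$ gives a simplicial map to $\widetilde W$ from a connected complex with at most $mM_j$ simplices. Its vertices project to a subset of $\Delta$ of diameter at most $mM_j$. Now apply \eqref{eq:gap} and \eqref{eq:window}.
\end{proof}

\begin{proposition}\label{prop:finiteness}
The group $G$ is of type $\F_\infty$.
\end{proposition}

\begin{proof}
Let $X_k$ be in phase $n$, and let $f$ be an $i$-sphere in $X_k$, with $2\leq i<n$. By Lemma~\ref{lem:descend} and Proposition~\ref{prop:local}(b), at some later level every descendant of $f$ is homotopic into some $K_m$. The union of the $K_m$ is aspherical, so at a still later level every descendant is null-homotopic. From level $k$ on, the maps \eqref{eq:tower} are injective on $\pi_i$, so $f$ is null-homotopic.

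Thus the finite complex $X_k$ has an $(n-1)$-connected universal cover, and $G_k$ is of type $\F_n$. This property is closed under extensions, so $G$ is of type $\F_n$ by \eqref{eq:split}. Since $n$ was arbitrary, we are done.
\end{proof}

\begin{lemma}\label{lem:embeds}
If $X_k$ is in phase $n$, then the maps $\pi_1(K_n)\to G_k$ and $\pi_1(K_n)\to\widehat H$ have the same kernel.
\end{lemma}

\begin{proof}
Let $\gamma$ be a loop in $K_n$. If it is trivial in $\widehat H$, then it is trivial in some $K_m$. So at some level all its descendants are trivial, and it is trivial in $G_k$.

Conversely, suppose that $\gamma$ bounds a disc in $X_k$. At each level, choose a child of the disc in a coordinate that carries the current complex $K_m$, using Proposition~\ref{prop:local}(a) or Proposition~\ref{prop:small}(b). The boundaries of these discs all represent $\gamma$ in $\widehat H$, up to conjugacy. By Lemma~\ref{lem:descend} and Proposition~\ref{prop:local}(b), we eventually obtain a disc in $N$ whose boundary lies in $Y'$. The component of $N$ containing $Y'$ retracts onto $Y'$, so $\gamma$ is trivial in $\widehat H$.
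\end{proof}

\subsection{Amenability}

\begin{proposition}\label{prop:amenable}
The group $G$ is amenable.
\end{proposition}

\begin{proof}
Let $n\geq n_0$, and let $T\subseteq G$ be the set of elements represented by edge loops of length at most $n$ in $X_1$. We find a finite non-empty set $F\subseteq G$ with $|Fg\setminus F|\leq|F|/n$ for all $g\in T$.

Let $k$ be the index in \eqref{eq:gap}, so that $X_{k+1}=X_n^*$. We first observe that the closure of any $2n$ blocks of $X_{k+1}$ carries an amenable subgroup of $G_{k+1}$. Indeed, by Proposition~\ref{prop:local}(b), the intersection of this subgroup with the base of $G_{k+2}\wr A_{k+1}$ lies in a finite product of conjugates of the image of $\pi_1(K_{n+1})$. That image is amenable by Lemma~\ref{lem:embeds}, and $A_{k+1}$ is amenable too.

Write $\Omega'=\Omega_1\times\cdots\times\Omega_{k-1}$. Let $T'\subseteq G_k$ be the finite set of all coordinates of elements of $T$ under \eqref{eq:split}. Each element of $T'$ is represented by an edge loop in $W$ of length at most $\lambda=nb_1\cdots b_k$. Take $F_\Delta$ as in (C2), with
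\[
m=3n\lambda|\Omega'|=3n^2M_k.
\]
The ball $U\subseteq\Delta$ of radius $C_nm+\lambda$ has diameter at most $8C_nn^2M_k$, which is less than $2^\ell/C_n$ by \eqref{eq:gap}. For $\omega\in\Omega_k$, let $H_\omega\leq G_{k+1}$ be the subgroup carried by $\bigcup_{g\in U}D(\omega,g)$. By \eqref{eq:window} and the observation above, $\prod_\omega H_\omega$ is amenable.

Let $(y,\delta)\in T'$, viewed in $G_k=G_{k+1}^{\Omega_k}\rtimes\Delta$, and let $g\in F_\Delta$. Lift the loop for $(y,\delta)$ to a path in $\widetilde W$ that starts over $g$. Its vertices lie over $U$, and its projection to $X_{k+1}^{\Omega_k}$ represents $gy$. Hence $gy\in\prod_\omega H_\omega$. There are finitely many such elements $gy$, so we can choose a F{\o}lner set $F_0\subseteq\prod_\omega H_\omega$ that is as invariant as we like under all of them. Since
\[
(x,g)(y,\delta)=(x\cdot gy,\,g\delta)\qquad\text{and}\qquad\frac{|F_\Delta\delta\setminus F_\Delta|}{|F_\Delta|}\leq\frac{\lambda}{m}=\frac1{3n|\Omega'|},
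\]
we can ensure that $F'=F_0\times F_\Delta$ satisfies $|F'z\setminus F'|\leq|F'|/(2n|\Omega'|)$ for all $z\in T'$.

Finally, put $F=(F')^{\Omega'}\times F_Q$, where $F_Q\subseteq Q_k$ is a F{\o}lner set with error at most $1/(2n)$ for the image of $T$. Adding the errors over the coordinates in \eqref{eq:split} gives $|Fg\setminus F|\leq|F|/n$ for all $g\in T$.
\end{proof}

The main results now follow.

\begin{proof}[Proof of Theorem~\ref{intro thm embedding}]
Given $H$, take the complexes $K_n$ from Lemma~\ref{lem:input}. The resulting group $G$ is amenable and of type $\F_\infty$, by Propositions~\ref{prop:amenable} and~\ref{prop:finiteness}. For large $n$, the image of $\pi_1(K_n)$ in $\widehat H$ contains $H$. So $H$ embeds in some $G_k$ by Lemma~\ref{lem:embeds}, and hence in $G$ by \eqref{eq:split}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro thm day}]
Let every $K_n$ be a point. Again $G$ is amenable and of type $\F_\infty$. If a loop in $X_1$ has trivial image in every $Q_k$, then all its descendants exist. By Lemma~\ref{lem:descend} and Proposition~\ref{prop:local}(b), they are eventually null-homotopic, so the loop is trivial. Thus $G$ embeds in the product of the residually finite groups $Q_k$, and is residually finite.

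Each $Q_k$ is a subgroup of $G$. Infinitely many of the $A_k$ are infinite, so the Hirsch lengths of the $Q_k$ are unbounded, and $G$ contains $\Z^m$ for every $m$. Therefore $G$ has infinite rational cohomological dimension. By Kropholler's theorem \cite{kropholler} it is not in $\HF$, and so it is not elementary amenable.
\end{proof}

\subsection{A question}

Our groups have a great deal of torsion, and infinite cohomological dimension is built into the construction. So the method says nothing about the following question, for which see \cite{degrijse}.

\begin{question}
Is every amenable group with a finite classifying space elementary amenable?
\end{question}

\appendix

\section{Highly acyclic virtually abelian groups}

In this appendix we prove a version of the Kan--Thurston theorem \cite{KT} with finite kernels, valid in a range of degrees. Whether finite groups can be highly acyclic is a question discussed in \cite{adem}. We know of no published construction, so we give a full proof. The use of a torus to kill mod $p$ homology goes back to Quillen \cite{quillen}.

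\begin{theorem}\label{thm:covers}
Let $n\geq2$, and let $Q$ be a perfect virtually abelian group with $H_j(Q)$ finite for $1\leq j\leq n+1$. Then there is an epimorphism $A\to Q$ with finite kernel, and a factorisation $BA\to P\to BQ$, such that:
\begin{itemize}
\item $\cA BQ\to BQ$ lifts to an $(n+1)$-connected map $\cA BQ\to P$;
\item the homotopy fibre of $BA\to P$ is $n$-acyclic.
\end{itemize}
In particular, $A$ is virtually abelian and $n$-acyclic.
\end{theorem}

Fix a prime $\rho>2n$ and put $t=n+5$. Let $J\leq(\Z/\rho)^t$ consist of the vectors with sum zero, and let $A_0=J\rtimes\Alt(t)$. This is a finite perfect group.

For a prime $p$ and a large integer $a$, put $q=p^{\rho^a}$ and $\nu=(q^\rho-1)/(q-1)$. Let $\Bbbk$ be the field with $q^\rho$ elements, and let $\mu\leq\Bbbk^\times$ be the subgroup whose order is the part of $\nu$ prime to $\rho$. Then $\nu$ divides $\rho|\mu|$. Modulo any prime divisor of $|\mu|$, the number $q$ has order $\rho$, so $p$ has order $\rho^{a+1}$. Hence all these prime divisors exceed $\rho^{a+1}$.

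Let $U=\Hom(\Bbbk,\Fp)\rtimes\mu$ act on $V=\Fp\oplus\Bbbk$ by the maps $(z,w)\mapsto(z+\varphi(w),xw)$. The automorphism $w\mapsto w^q$ of order $\rho$ normalises this action. So $\mathbf U=U^t$ has an action of $A_0$, and $\mathbf V=V^{\otimes t}$ is a module for $\mathbf U\rtimes A_0$, with the fixed vector $v_0=(1,0)^{\otimes t}$. All tensor products here are over $\Fp$.

\begin{lemma}\label{lem:cone}
Let $a$ be large, and let $M$ be a finite $\Fp$-vector space with trivial action. Then $(M\otimes\mathbf V)\rtimes\mathbf U\to\mu^t$ is an isomorphism on $H_j$ for $j\leq n$. Moreover, $H_j(\mu^t)$ has no $J$-coinvariants for $1\leq j\leq n$.
\end{lemma}

\begin{proof}
We first show that $|\mu|$ divides no sum $\Sigma$ of between $1$ and $n$ powers of $p$. Modulo $\nu$, each power has the form $p^yq^j$, with $p^y<q$ and $j\in\Z/\rho$. Since $\rho>2n$, two consecutive values of $j$ do not occur. After multiplying by a power of $q$, we may therefore assume that $0\leq j\leq\rho-3$ throughout. Then $0<\rho\Sigma<\rho nq^{\rho-2}<\nu$, provided $q>\rho n$, which proves the assertion. It follows that the tensor powers of $\Bbbk$ and of its dual have no $\mu$-invariants in degrees $1,\ldots,n$.

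Call a functor $T$ on finite $\Fp$-vector spaces \emph{small} if $T(0)=0$ and the maps that it induces on $\Hom$-sets have vanishing $(n+1)$-fold differences. For example, $H_j(M\otimes-;\Fp)$ is small for $1\leq j\leq n$, by the K\"unneth formula.

Let $T$ be small, let $k=\dim\Bbbk$, and let $I$ be the augmentation ideal in the $\Fp$-group algebra of $\Hom(\Fp^k,\Bbbk)$. Then $T(\Bbbk)$ is a $\mu$-equivariant quotient of $(I/I^{n+1})\otimes T(\Fp^k)$, and $I^j/I^{j+1}$ is a quotient of $(\Bbbk^k)^{\otimes j}$. So $T(\Bbbk)_\mu=0$, and similarly for the dual of $\Bbbk$. In particular, $U$ and $\mathbf U$ have no mod $p$ homology in degrees $1,\ldots,n$.

Next we claim that $T(V)_U=0$. Applying the above to the kernel of $T(\Fp\oplus-)\to T(\Fp)$ shows that $T(\Fp)$ maps onto $T(V)_U$. Let $x\in T(\Fp)$. Viewing $v\in V$ as a map $\Fp\to V$, let $f(v)$ be the class of $T(v)x$ in $T(V)_U$. For $w\neq0$, the vectors $(1,w)$ and $(0,w)$ lie in the same orbit, so $f(1,w)-f(0,w)=0$. Taking an $(n+1)$-fold difference along independent vectors shows that this also holds for $w=0$. So the class of $x$ is $f(1,0)=f(0,0)=0$, as claimed.

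It follows that $H_j(U^i;T(V^{\otimes i}))=0$ for $j<i$ and all small $T$. Indeed, the inductive step follows from the Lyndon--Hochschild--Serre spectral sequence, by applying the claim to the small functor $H_i(U^i;T(V^{\otimes i}\otimes-))$. Since $t>n$, the same spectral sequence shows that $(M\otimes\mathbf V)\rtimes\mathbf U$ has no mod $p$ homology in degrees $1,\ldots,n$. Its map to the $p'$-group $\mu^t$ has a $p$-group as kernel, so the first statement follows.

For the second, let $l$ be a prime dividing $|\mu|$, and consider a K\"unneth summand $\bigotimes_iH_{j_i}(\mu;\mathbb F_l)$ of total degree between $1$ and $n$. Some $j_i$ is positive and some $j_{i'}$ is zero. The element of $J$ with entries $1$ at $i$ and $-1$ at $i'$ acts on the summand by $q^{\lceil j_i/2\rceil}\neq1$. So $\mu^t\rtimes J$ has no mod $l$ homology in degrees $1,\ldots,n$, and hence no $l$-torsion in its integral homology in these degrees. As $l\neq\rho$, this torsion is the $l$-part of the coinvariants.
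\end{proof}

Call a space \emph{$\pi$-finite} if it is connected and the product of its homotopy groups is finite.

\begin{lemma}\label{lem:realise}
Let $A$ be a virtually abelian group with a homomorphism to $A_0$. Let $Z$ be the homotopy fibre of a map $u\colon BA\to K(\Fp,m)$, with $m\geq2$. Suppose that $Z\to P$ is a map whose homotopy fibre is $\pi$-finite, with fundamental group mapping onto $A_0$. Then there is an epimorphism $A'\to A$ with finite kernel, and a map $BA'\to Z$ over $BA$ with $\pi$-finite fibre, such that the induced map of homotopy fibres over $P$ is an isomorphism on $H_j$ for $j\leq n$.
\end{lemma}

\begin{proof}
Let $M$ be a finite $\Fp A$-module, and let $\Lambda\leq A$ be a free abelian subgroup of finite index that acts trivially on it. Every class of positive degree in $H^*(A;M)$ vanishes on $p\Lambda$, and hence dies in a finite coinduced module. So dimension shifting gives an exact sequence of finite modules
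\[
0\to\Fp\to M_{m-2}\to\cdots\to M_0\to0,
\]
and a class $z\in H^2(A;M_0)$ that is sent to $u$ by the connecting maps.

The simplicial abelian group associated to a chain complex $M_*$ by the Dold--Kan correspondence contains $M_0$ as a constant subgroup. So a cocycle for $z$ defines an extension of $A$ by this simplicial group. Write $Z(A,M_*)$ for its classifying space. For the complex above, this is the fibration over $BA$ with fibre $K(\Fp,m-1)$ and $k$-invariant $\pm u$, so it is $Z$. If $M_*$ has length zero, then $Z(A,M_*)$ is the classifying space of an extension of $A$ by a finite group.

Suppose that $M_*$ has length $j\geq1$. We show how to reduce the length. Put $\widetilde A=\mathbf U\rtimes A$, where $A$ acts through $A_0$. Let $\widetilde M_*$ be the complex of $\widetilde A$-modules obtained from $M_*$ by adding the summand $M_j\otimes\mathbf V$ in degree $j-1$. The differential is zero on this summand, and is $x\mapsto(dx,x\otimes v_0)$ on $M_j$. We use the inflated cocycle, with values in $M_0\subseteq\widetilde M_0$. The top differential is now injective. Replacing it by its cokernel gives a complex of length $j-1$, and does not change the homotopy type of $Z(\widetilde A,\widetilde M_*)$.

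The map $Z(\widetilde A,\widetilde M_*)\to Z(A,M_*)$ comes from a surjection of simplicial groups, whose kernel has the form $(M\otimes\mathbf V)\rtimes\mathbf U$ in each simplicial degree. So its homotopy fibre is $\pi$-finite. By Lemma~\ref{lem:cone}, in degrees up to $n$ this fibre has the homology of $\mu^t$, with the fundamental group of the base acting through $A_0$.

Let $\Psi$ be the homotopy fibre of $Z(A,M_*)\to P$. Choose $a$ so large that $|\mu|$ is prime to the orders of the homotopy groups of $\Psi$. For $1\leq i\leq n$, the homology of $\Psi$ with coefficients in $H_i(\mu^t)$ then reduces to the coinvariants. These vanish by Lemma~\ref{lem:cone}, since $\pi_1(\Psi)$ maps onto $A_0$. By the Serre spectral sequence, the new fibre over $P$ has the same homology as $\Psi$ in degrees up to $n$. It is again $\pi$-finite, and its fundamental group maps onto $A_0$. We can therefore repeat the step until the length is zero.
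\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:covers}]
Suppose that a space $P$ is $(m-1)$-acyclic, with $m\geq2$, and that $H_m(P)$ is finite and non-zero. Choose a map $u\colon P\to K(\Fp,m)$ that is onto on $H_m$. It factors through the $(m-1)$-connected space $P^+$. So its homotopy fibre is $(m-1)$-acyclic, has $m$-th homology equal to the kernel of $u_*$, and has the same acyclisation and rational homology as $P$. We call passing to this fibre a \emph{reduction}.

Start with $BA_0$, and alternate reductions with applications of Lemma~\ref{lem:realise}, taking the space $P$ in that lemma to be a point. After finitely many steps, we obtain a finite $n$-acyclic group $F_0$ that maps onto $A_0$.

Now start with $P=BQ$ and $A=Q\times F_0$. The homotopy fibre of $BA\to P$ is $\pi$-finite and $n$-acyclic, and its fundamental group maps onto $A_0$. Given a reduction $P'\to P$, let $Z$ be the homotopy pullback of $BA$ to $P'$. Lemma~\ref{lem:realise}, applied to $Z\to P'$, gives a map $BA'\to P'$ whose fibre has the same three properties. After finitely many reductions, $P$ is $(n+1)$-acyclic. Then $P^+$ is $(n+1)$-connected, so $\cA BQ\simeq\cA P\to P$ is $(n+1)$-connected.
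\end{proof}

\end{document}
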